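\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsfonts}
\newtheorem{thm}{Theorem}
\newtheorem{lmm}{Lemma}
\newtheorem{prp}{Proposition}
\newtheorem{defn}{Definition}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\proof}{\noindent{\bf Proof. }}
\newcommand{\cq}{\hfill$\square$\medskip}

\title{On the H\"older sphericity of the Brownian map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the Brownian map is the image of the round $2$-sphere under a
homeomorphism that is H\"older continuous of every order less than $1/2$,
and that the order $1/2$ is impossible. For the $\gamma$-Liouville quantum
gravity sphere, of dimension $d_\gamma$, the critical order is $2/d_\gamma$.
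Both results come from a deterministic parametrization theorem for geodesic
spheres, whose only assumption is a bound on covering numbers.
\end{abstract}

\section{Introduction}

The scaling limit of random planar quadrangulations is a compact geodesic
space $(S,D)$ with a probability measure $\mu$, called the Brownian map
\cite{LG13,Mie13}. It has Hausdorff dimension $4$ \cite{LG07}, and yet it is
homeomorphic to the $2$-sphere. The latter fact was obtained by Le Gall \&
Paulin \cite{LGP} from Moore's theorem, and again by Miermont \cite{Mie08}
from Whyburn's theory of regular convergence. Neither argument says how
regular the homeomorphism can be. Miller \& Sheffield \cite{MS} later
identified $S$ with a Liouville quantum gravity (LQG) surface, which provides
a particular homeomorphism $\Sp\to S$, the conformal one. It is H\"older
continuous, with critical exponent $5/6-2/\sqrt6\approx0.017$
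\cite[Theorem 1.7]{DFGPS}, and we know of no better parametrization in the
literature. In the other direction, the dimension only excludes exponents
above $1/2$.

To find the best exponent of a homeomorphism from a smooth space onto a
fractal one is the H\"older equivalence problem, posed by Gromov \cite{Gro}
for Carnot groups. This paper solves it for the Brownian map. The sphere
$\Sp$ always carries its round metric, and a map $f$ is $\alpha$-H\"older if
$$[f]_\alpha:=\sup_{x\ne y}\frac{d(f(x),f(y))}{|x-y|^\alpha}<\infty\,.$$

\begin{thm}\label{T1}
Almost surely, there is a homeomorphism $\Sp\to S$ that is $\alpha$-H\"older
for every $\alpha<1/2$, and there is no $1/2$-H\"older surjection $\Sp\to S$.
\end{thm}

The method applies to all subcritical LQG metrics, for which we refer to
\cite{DFGPS,GM}. We write $d_\gamma>2$ for their Hausdorff dimension.

\begin{thm}\label{T2}
Let $\gamma\in(0,2)$ and let $S_\gamma$ be the unit area $\gamma$-quantum
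sphere with its LQG metric. Almost surely, there is a homeomorphism
$\Sp\to S_\gamma$ that is $\alpha$-H\"older for every $\alpha<2/d_\gamma$,
and there is no $\alpha$-H\"older surjection for any $\alpha>2/d_\gamma$.
\end{thm}

\noindent{\bf Remarks.}

\noindent$\bullet$ Our homeomorphisms are not canonical, and we obtain no
modulus of continuity for their inverses. Those of Theorem \ref{T1} cannot
preserve area: we show at the end of the paper that this would force
$\alpha\le1/3$.

\medskip
\noindent$\bullet$ The uniformization theorem of Bonk \& Kleiner \cite{BK}
is of no help here, since the Brownian map is not even doubling \cite{Tro}.
Miller \& Tian \cite{MT1,MT2} have recently studied its quasisymmetric
geometry, proving that it has conformal dimension $2$ and is
quasisymmetrically rigid. We do not use these results.

\bigskip
The closest earlier construction is that of Wenger \& Young \cite{WY}, which
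goes back to Kaufman \cite{Kau}. To fill a loop by a H\"older disc, one cuts
it into smaller loops, gives each of these a small round disc in the source,
collapses the rest of the source onto the cuts, and iterates. We borrow this
scheme. The maps it produces are very far from injective, and most of our
work goes into replacing the collapse by a homeomorphism without loss in the
exponent. Probability only enters in Section \ref{sec:random}.

\section{Geodesic spheres and covering numbers}

Let $(X,d)$ be a compact metric space. We let $N(r,w)$ be the largest
cardinality of a subset of $X$ of diameter at most $r$ whose points are at
mutual distances at least $w$.

\begin{defn}
We say that $X$ has quasi-Assouad dimension at most $p$ if for every $\eps>0$
there is $C_\eps<\infty$ such that
\begin{equation}\label{qa}
N(r,w)\le C_\eps\,w^{-\eps}(r/w)^p\,,\qquad 0<w\le r\le1\,.
\end{equation}
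\end{defn}

This dimension was introduced by L\"u \& Xi \cite{LX}. The factor $w^{-\eps}$
is what makes room for random spaces. Here is our deterministic result.

\begin{thm}\label{T3}
Let $X$ be a geodesic space homeomorphic to $\Sp$, with quasi-Assouad
dimension at most $p$, where $p>2$. Then there is a homeomorphism $\Sp\to X$
that is $\alpha$-H\"older for every $\alpha<2/p$.
\end{thm}

Nothing quantitative is assumed about the topology, so $X$ may have
arbitrarily thin bottlenecks. On the other hand, the geodesic assumption
cannot be dropped. Indeed, the double of the unit square with the metric
$|x-x'|+|y-y'|^{1/(p-1)}$ satisfies (\ref{qa}). Any homeomorphism from $\Sp$
onto it maps some smooth arc onto a curve along which $y$ varies. Such a
curve has dimension at least $p-1$, which forces $\alpha\le1/(p-1)<2/p$.

\section{Cells}

In this section and the next, $X$ is as in Theorem \ref{T3}, and we fix
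$b\in(2/p,1)$. The constants $c,C>0$ depend only on $b$ and may change from
line to line. We let $\D$ be the closed unit disc, $\D^\circ$ its interior
and $\T$ its boundary, also identified with $\mathbb{R}/2\pi\mathbb{Z}$. We
use the Schoenflies theorem and elementary plane topology \cite{New} freely.

\begin{defn}
A cell is a continuous map $\ph:\D\to X$ which is injective on $\D^\circ$,
sends $\D^\circ$ and $\T$ to disjoint sets, and whose boundary map $\ph|_\T$
is Lipschitz and constant on no arc. Its size is
$\max(\diam\ph(\D),[\ph|_\T]_b)$. To reparametrize $\ph$ is to replace it by
$\ph\circ\theta$, where $\theta$ is a homeomorphism of $\D$ fixing $\T$
pointwise.
\end{defn}

The set $\ph(\D^\circ)$ is open, with boundary $\ph(\T)$. No nontrivial
continuum is mapped to a point, and this has two consequences. First, by
compactness, connected subsets of $\D$ with a small image have a small
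diameter. Second, a path in $\ph(\D^\circ)$ that ends on $\ph(\T)$ lifts to a
path that ends at a definite point of $\T$.

The {\em length} of a path in $\D$ will mean the length of its image in $X$.
For $z\in\D^\circ$, a geodesic from $\ph(z)$ to a nearest point of $\ph(\T)$
lifts to an arc from $z$ to $\T$, which we call an {\em exit arc}. Its length
and diameter tend to $0$ uniformly as $z$ approaches $\T$.

A {\em graph} is a finite connected graph embedded in $\D$ and containing
$\T$. A {\em chart} of a face $F$ is a homeomorphism $\chi:F\to\D^\circ$
whose inverse extends continuously to $\D$ and runs along the boundary of $F$
edge by edge. Then $\ph\circ\chi^{-1}$ is a cell as soon as its boundary map
is Lipschitz. Reparametrizing this cell amounts to a reparametrization of
$\ph$ supported in $F$.

\subsection{Estimates on the lengths of loops}

\begin{lmm}\label{loop}
Let $\eps>0$. For $w$ small enough, and for all $x,o\in X$ with
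$d(x,o)\ge4w$, there is a Jordan curve of length at most $w^{1-\eps}$ in
$\{w<d(x,\cdot)<4w\}$ that separates $x$ from $o$.
\end{lmm}

\proof Call a loop in the annulus $X\setminus\{x,o\}$ odd if it is nonzero in
homology mod $2$. The compact sets $\{d(x,\cdot)\le2w\}$ and
$\{d(x,\cdot)\ge3w\}$ are disjoint, so the open set $A$ between them contains
an odd loop. By approximation we can take it piecewise geodesic.

Let $V$ be a maximal $w/10$-separated subset of $A$, and fix a geodesic
between any two points of $V$ at distance at most $3w/10$. Cut the loop into
pieces of length at most $w/10$, and join each cutting point by a geodesic to
a nearest point of $V$. This writes the loop, mod $2$, as a sum of
quadrilaterals of length at most $w$ and of cycles made of at most $|V|$ of
the fixed geodesics. All of them lie in $\{w<d(x,\cdot)<4w\}$, and one of them
is odd. By (\ref{qa}), its length is at most $w^{1-\eps}$ for small $w$. A
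shortest odd loop in its trace is simple, as it could otherwise be split at a
double point. \cq

\subsection{Parallel curves}

The next lemma is the source of injectivity. It pushes the boundary of a cell
into the interior. The length may grow a lot in the process, but the H\"older
constant hardly changes.

\begin{lmm}\label{ring}
Let $\ph$ be a cell with boundary map $\beta$, let $q\ge24$ be an integer,
and let $\rho\in[1/2,1)$, $\delta>0$. One can reparametrize $\ph$, and cut
$\{\rho\le|z|\le1\}$ by $q$ radial segments (rungs) into pieces (bricks) of
angular widths between $\pi/q$ and $3\pi/q$, so that the following holds.
\begin{enumerate}
\item[(i)] The curve $\beta'(t)=\ph(\rho e^{it})$ is Lipschitz, satisfies
$\sup_td(\beta(t),\beta'(t))\le\delta$, and
$d(\beta'(t),\beta'(t'))\le d(\beta(t),\beta(t'))+\delta|t-t'|^b$.
\item[(ii)] The map $\ph$ is $\delta$-Lipschitz on each rung.
\item[(iii)] The brick bordering an arc $I\subset\T$ is mapped into the
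$\delta$-neighborhood of $\beta(I)$.
\end{enumerate}
\end{lmm}

\proof Let $L\ge1$ be a Lipschitz constant for $\beta$, and fix $b'\in(b,1)$.
Cut $\T$ into $m$ arcs of length $h=2\pi/m$, and set $w=2Lh$. All limits are
taken as $m\to\infty$.

\smallskip
{\em Cross-cuts.} Let $I$ be one of the arcs and $x\in\beta(I)$. Lemma
\ref{loop} gives a Jordan curve $J\subset B(x,4w)$ of length at most $w^{b'}$
that separates $\beta(I)$ from $\ph(0)$. The set $\ph^{-1}(J)\cap\D^\circ$
separates $0$ from the points near $I$. Since $\D^\circ$ is homeomorphic to
the plane, one of its components $A$ does so as well. Now $A$ is the lift of
a component of $J\cap\ph(\D^\circ)$. It has diameter $o(1)$ and lies within
$o(1)$ of $\T$, uniformly in $I$. It cannot be a closed curve, or an arc with
both ends at the same point of $\T$, as such a curve would leave both $0$ and
$I$ on its outside. So $A$ is a cross-cut of $\D$, and it separates from $0$
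an open arc of $\T$ that contains $I$ and has length $o(1)$.

\smallskip
{\em A chain.} From these open arcs extract a minimal cover $(u_j,v_j)$ of
$\T$, indexed cyclically, and let $A_j$ be the corresponding cross-cuts. By
minimality,
$$u_j<u_{j+1}<v_j\le u_{j+2}\,,\qquad v_j<v_{j+1}\,.$$
In particular $u_{j+2}-u_j\ge h$. Also, the endpoints of $A_j$ and $A_{j+1}$
are interlaced, so these arcs meet at some $z_j\in\D^\circ$. Let
$\tau_j=(u_{j-1}+u_j)/2$, and let $c_0:\T\to\D^\circ$ follow $A_j$ from
$z_{j-1}$ to $z_j$ during $[\tau_j,\tau_{j+1}]$, at constant speed in $X$.
This time interval contains $u_j$ and has length at least $h/2$. Thus $c_0$
converges uniformly to the identity of $\T$, and $\ph\circ c_0$ is
$4Lw^{b'-1}$-Lipschitz.

Let $t<t'$ belong to the time intervals of indices $j\le j'$. If $j'\ge j+2$,
then $u_{j+1}$ and $u_{j'-1}$ lie in $[t,t']$, and their images under $\beta$
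are within $16w$ of $\ph(c_0(t))$ and $\ph(c_0(t'))$ respectively. If
$j'\le j+1$, these last two points are within $16w$ of each other. In all
cases,
$$d\big(\ph(c_0(t)),\ph(c_0(t'))\big)\le
\min\big(L|t-t'|+32w,\ 4Lw^{b'-1}|t-t'|\big)\,.$$
Using the first bound for $|t-t'|\ge w$ and the second one otherwise, we get
$[\ph\circ c_0]_{b'}\le CL$, for all large $m$.

\smallskip
{\em A simple curve.} We erase the loops of $c_0$, standing still during the
erased times. Precisely, consider the nonempty closed sets $E\subset\T$ such
that each complementary arc is shorter than $\pi$ and $c_0$ takes the same
value at its two ends. These arcs then have length $o(1)$. By Zorn's lemma
there is a minimal such $E$. Let $c_1$ equal $c_0$ on $E$ and be constant on
the closure of each complementary arc. Any two values $c_1(t),c_1(t')$ are
values of $c_0$ at times no further apart than $t$ and $t'$, so the above
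bounds persist. By minimality, $c_1$ is a weakly monotone parametrization of
a Jordan curve.

Write $c_1=\sigma\circ g$, where $\sigma$ has constant speed in $X$ and $g$
is a nondecreasing Lipschitz circle map of degree one. Replace $g$ by
$(1-\lambda)g+\lambda\,{\rm id}$. As $\lambda\to0$ with $m$ fixed, the
resulting injective curves converge uniformly to $c_1$ with bounded Lipschitz
constants in $X$. For $\lambda$ small we therefore get an injective curve
$c$, converging uniformly to the identity as $m\to\infty$, such that
$\ph\circ c$ is Lipschitz and $[\ph\circ c]_{b'}\le CL$.

\smallskip
{\em Rungs.} Fix $q$ equally spaced points $s_i\in\T$. Take an exit arc from
$c(s_i)$ and keep the part that follows its last visit to $c$. These $q$ arcs
shrink to the points $s_i$ and their lengths tend to $0$. Hence they are
disjoint for large $m$. Let $t_i$ be their ends on $\T$. After a piecewise
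linear time change of $c$ with slopes tending to $1$, the $i$-th arc starts
at $c(t_i)$. By the Schoenflies theorem, we can reparametrize $\ph$ so that
$c$ becomes $t\mapsto\rho e^{it}$ and the arcs become rungs, run at constant
speed in $X$. Then (ii) holds for large $m$. So does (iii), because the $q$
domains between $c$ and $\T$ shrink to the arcs $[s_i,s_{i+1}]$.

Finally, $\beta'\to\beta$ uniformly and $[\beta']_{b'}\le CL$. Choose
$\tau>0$ with $CL\tau^{b'-b}\le\delta$. The last inequality in (i) follows
from the H\"older bound when $|t-t'|\le\tau$, and from uniform convergence
when $|t-t'|>\tau$. \cq

For $z\ne0$ we write $\hat z=z/|z|$.

\begin{lmm}\label{wall}
Let $\ph$ be a cell whose boundary map $\beta$ is $L$-Lipschitz, and let
$q\ge24$, $\delta>0$. There is a graph $W$, made of the circles of radii
$1-j/(2q)$, $0\le j\le q$, and of $q$ rungs in each ring between them, with
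bricks of angular widths between $\pi/q$ and $3\pi/q$, such that after a
reparametrization $\ph|_W$ is Lipschitz,
\begin{equation}\label{walleq}
d(\ph(z),\ph(z'))\le d(\beta(\hat z),\beta(\hat z'))+\delta|z-z'|^b\,,
\qquad z,z'\in W\,,
\end{equation}
and the image of each brick has diameter at most $3\pi L/q+\delta$.
\end{lmm}

\proof Apply Lemma \ref{ring} $q$ times, each time to the disc left inside
the previous ring, with a parameter $\delta'$ much smaller than $\delta/q^2$.
The bound on the bricks follows. Moreover
$d(\ph(z),\beta(\hat z))\le Cq\delta'$ on $W$, which gives (\ref{walleq})
when $|z-z'|\ge1/(10q)$. Two closer points either lie on a common rung, or
are joined in $W$ by an arc of a circle from angle $\hat z$ to angle
$\hat z'$ together with at most two radial pieces of Euclidean length at most
$|z-z'|$. We conclude by (i) and (ii). \cq

\subsection{Cutting a cell into polygons}

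A {\em polygon} is a face whose boundary, read in a chart, is divided into
arcs called sides. A side may consist of several edges of the graph. Cutting
a disc along a short chord between opposite sides is a classical device, see
for instance \cite{Pap}.

\begin{lmm}\label{cut}
Let $\ph$ be a cell with $\diam\ph(\D)\le r$, let $w>0$, and let $\T$ be
divided into $q\ge24$ arcs. By adding arcs of length at most $4w$ to $\T$,
one can form a graph $\Gamma$ with at most $C(q+N(r,w))$ edges, with the
following properties. Every face is a polygon with at most $23$ sides, each
of which is part of one of the $q$ arcs or of one added arc. Every point of
$\ph(\D)$ is within distance $w$ of $\ph(\Gamma)$.
\end{lmm}

\proof Start from $\Gamma=\T$. As long as some point of $\ph(\D)$ is at
distance more than $w$ from $\ph(\Gamma)$, take a geodesic from it to a
nearest point of $\ph(\Gamma)$, and add the lift of its final portion of
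length $w$. The images of the free tips of these arcs are $w$-separated, so
there are at most $N(r,w)$ steps. We end with a single polygon, which has at
most $q+3N(r,w)$ sides, and the last property holds from now on.

Let $F$ be a polygon with $k\ge24$ sides, viewed as a cell through a chart.
Divide its boundary into four consecutive closed arcs $I_1,\dots,I_4$ of at
least six sides each. Let $I_i'$ be the interior of the union of $I_i$ and
the two adjacent sides. Let $U_i$ consist of $I_i'$ and of the points of
$\D^\circ$ joined to $I_i'$ by a path of length less than $2w$ that only
meets $\T$ at its end. Exit arcs have length at most $w$, and are small when
they start near $\T$. So the sets $U_i$ cover $\D$ and are relatively open.

We claim that $U_1\cap U_3$ or $U_2\cap U_4$ is nonempty. Otherwise, let
$f_i$ be the Euclidean distance to $\D\setminus U_i$. By the
Poincar\'e--Miranda theorem, $(f_1-f_3,f_2-f_4)$ vanishes somewhere. At that
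point all four $f_i$ vanish, which is impossible.

Hence there is a cross-cut of length at most $4w$ from $I_1'$ to $I_3'$, or
from $I_2'$ to $I_4'$, and we add it to $\Gamma$. It splits $F$ into two
polygons with at least $5$ sides each and at most $k+4$ sides in total. The
sides of the other polygons are left as they were. If $k_F$ denotes the
number of sides of $F$, the sum $\sum_F(k_F-4)$ does not increase, and each
of its terms is at least $1$. So the procedure stops after at most
$q+3N(r,w)$ cuts, each of which adds at most three edges. \cq

\subsection{A planar representation}

We now redraw the graph so that each face contains a round disc of the
largest possible order of magnitude. All other distortions only need to be
polynomial in the number of edges.

\begin{lmm}\label{draw}
Let $\Gamma$ be a graph with at most $n$ edges, made of a ring of bricks as
in Lemma \ref{ring} and of a graph in the disc that the ring surrounds. Let
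each edge be parametrized by $[0,1]$, at constant Euclidean speed for the
edges of $\T$. In each face, allot positive durations with sum $2\pi$ to the
successive edges of the boundary. After $\Gamma$ and its parametrizations are
moved by a suitable homeomorphism of $\D$ fixing $\T$, the following holds.
\begin{enumerate}
\item[(i)] Any $x,y\in\Gamma$ with $|x-y|\le n^{-C}$ are joined by at most
two pieces of edges, of parameter lengths at most $n^C|x-y|$.
\item[(ii)] Each face $F$ has a locally $n^C$-Lipschitz chart $\chi_F$, whose
inverse runs through the edges at constant parameter speed in the allotted
durations, and which maps some round disc of radius $c/\sqrt n$ onto
$\frac12\D$ by a similarity.
\end{enumerate}
\end{lmm}

\proof Call a homeomorphism {\em tame} if it and its inverse are locally
$n^C$-Lipschitz. We will compose a bounded number of such maps. If $g$ is an
increasing $n^C$-Lipschitz homeomorphism of $\T$, then
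\begin{equation}\label{interp}
(t,u)\mapsto((1-u)t+ug(t),u)
\end{equation}
is a homeomorphism of $\T\times[0,1]$ which interpolates between the identity
and $g$. It is $n^C$-Lipschitz, and it is tame if $g$ is.

\smallskip
{\em Straightening.} Give length $1$ to every edge, and fill each face of
degree $k$ with a cone of $k$ equilateral triangles. This yields a polyhedral
disc $K$, which we identify topologically with $\D$, respecting the
parametrizations of the edges. The ring is tamely homeomorphic to a cylinder.
The part of $K$ inside the ring becomes a simple triangulation after two
barycentric subdivisions. Split its boundary into three arcs and join them to
three new vertices, so as to get a simple triangulation $K'$ with a
triangular outer face. The added annulus is also tamely a cylinder, so by
(\ref{interp}) there is a tame homeomorphism from $K$ to $K'$.

By the theorem of de Fraysseix, Pach \& Pollack \cite{FPP}, a simple plane
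triangulation with $O(n)$ vertices has a straight-line drawing with integer
coordinates of size $O(n)$. Each triangle of this drawing of $K'$ has area at
least $1/2$ and diameter $O(n)$, so the drawing is a tame map onto a
triangle. We obtain a tame homeomorphism $K\to\D$, and (\ref{interp}) lets us
make it the identity on $\T$. Move $\Gamma$ by this map. Property (i) holds
in $K$, hence in $\D$, and it will survive further tame changes. The cones
provide tame charts, in which all edges of a face take equal times.

\smallskip
{\em Similarities.} The maps used so far are built, on $n^C$ pieces, from
affine maps, polar coordinates and (\ref{interp}). So each face contains a
disc of radius $n^{-C}$, with center $z_F$ say, on which its chart is smooth
with second derivatives at most $n^C$. Using a cut-off function, replace the
chart by its affine approximation on a smaller disc. In polar coordinates
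this approximation reads $(\varrho,t)\mapsto(\varrho R(t),g(t))$. Deform $g$
to the identity in one annulus, and $R$ to its minimum in a smaller one. The
chart is still tame, and is now a similarity within distance $n^{-C}$ of
$z_F$.

\smallskip
{\em Moving the points.} The points $z_F$ are $n^{-C}$ away from each other
and from $\T$. A radial contraction brings them into $[-1/2,1/2]^2$. In this
square choose target points that are $c/\sqrt n$ apart and whose ordinates
are $c/n$ apart. We reach the targets in three moves. Small horizontal moves
in disjoint discs make the abscissae $n^{-C}$ apart. Vertical moves in
disjoint vertical strips then give each point the ordinate of its target.
Horizontal moves in disjoint horizontal strips give it the right abscissa.
Each move is realized by a tame map supported in $[-2/3,2/3]^2$, piecewise
linear on horizontal or vertical lines, which is a translation within
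$n^{-C}$ of each point. Radial dilations in disjoint discs around the targets
then enlarge the discs of radius $n^{-C}$ to radius $c/\sqrt n$.

Move $\Gamma$ and the charts by these maps. Compose each chart with a tame
homeomorphism of $\D$, fixing $\T$, that sends the image of the round disc
onto $\frac12\D$ by a similarity. Finally, use (\ref{interp}) in
$\{1/2\le|z|\le1\}$ to pass from equal durations to the allotted ones. Here
$g$ is $Cn$-Lipschitz, so (ii) holds. \cq

\subsection{The subdivision step}

\begin{prp}\label{step}
Let $\ph$ be a cell of size at most $r$, let $0<w\le r$ and $\eps>0$, and set
$n=N(r,w)+(r/w)^{1/b}$. One can reparametrize $\ph$ and find a graph $\Sigma$
such that
$$[\ph|_\Sigma]_b\le n^Cr\,,$$
and each face $F$ of $\Sigma$ has a locally $\Lambda_F$-Lipschitz chart
$\chi_F$ for which $\ph_F=\ph\circ\chi_F^{-1}$ is a cell of one of two types.
\begin{itemize}
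\item Cores: $\chi_F$ is a similarity of ratio $\Lambda_F\in[2,C\sqrt n]$,
and $\ph_F$ has size at most $C_0w$, where $C_0\ge1$ depends only on $b$.
\item Bricks: $\diam F\le\eps$, $\Lambda_F\ge1$, and $\ph_F$ has size at most
$\eps\Lambda_F^{-b}$.
\end{itemize}
\end{prp}

\proof Apply Lemma \ref{ring} with $24\lceil(r/w)^{1/b}\rceil$ rungs,
$\rho=1/2$ and $\delta=w$. Then apply Lemma \ref{cut} to the inner disc, with
its boundary divided by the rungs. We get a graph $\Gamma$ with at most $Cn$
edges, whose faces, including those of the ring, have at most $23$ sides.

Parametrize the pieces of the two circles by the angle, the rungs by the
radius, and the added arcs by length. When any side or edge is rescaled to
the time interval $[0,1]$, its image in $X$ is Lipschitz, and is $b$-H\"older
with constant at most $Cw$. For the pieces of circles this is because they
span an angle at most $C(w/r)^{1/b}$ and have $b$-H\"older constant at most
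$Cr$. Moreover, the image of each face has diameter at most $Cw$.

Redraw $\Gamma$ by Lemma \ref{draw}, reparametrizing $\ph$ accordingly, with
durations chosen so that the sides of any face take equal times and are run
at constant parameter speed. Each face $G$ of $\Gamma$ becomes a cell of size
at most $Cw$. Part (i) of that lemma gives $[\ph|_\Gamma]_b\le n^Cr$: for
pairs of points at distance more than $n^{-C}$ we simply use
$\diam\ph(\D)\le r$.

Let $L\ge1$ bound the Lipschitz constants of the boundary maps of these
finitely many cells. We have no control on $L$, and need none. Apply Lemma
\ref{wall} to each of them, with $q$ very large and $\delta=1/q\le w$. Let
$\Sigma$ be the union of $\Gamma$ and of the graphs $\chi_G^{-1}(W)$. By
(\ref{walleq}), each cell is $b$-H\"older on its graph $W$ with constant at
most $Cw$. Given $x,y\in\Sigma$, cut the segment $[x,y]$ at its first and
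last points on $\Gamma$, if there are any. The middle piece has both ends on
$\Gamma$. Any other piece lies in a face $G$, where $\chi_G$ is
$n^C$-Lipschitz along it and sends its ends to $W$. This proves the bound on
$[\ph|_\Sigma]_b$.

The faces of $\Sigma$ that correspond to $\frac12\D$ are the cores, with
charts $2\chi_G$. A brick of $W$, dilated by $q$, is uniformly bi-Lipschitz
equivalent to $\D$. This gives the other faces charts with
$\Lambda_F=Cqn^C$, and by Lemma \ref{wall} the corresponding cells have size
at most $CL/q$. Since $b<1$, this is at most $\eps\Lambda_F^{-b}$ for large
$q$. Their Euclidean diameters tend to $0$ as $q\to\infty$, by uniform
continuity of the maps $\chi_G^{-1}$. \cq

\section{Proof of Theorem \ref{T3}}

For each fixed $k\ge2$, (\ref{qa}) shows that the choice $w=r^{1+1/k}$ gives
$n\le(r/w)^{p+1/k}$ in Proposition \ref{step} for all small $r$. Letting $k$
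grow slowly, we find a function $w(r)\le r/(2C_0)$ such that, as $r\to0$,
\begin{equation}\label{scales}
r/w(r)\to\infty\,,\qquad n\le(r/w(r))^{p+o(1)}\,,\qquad n=r^{-o(1)}\,.
\end{equation}

\noindent{\bf Construction.} By Lemma \ref{loop}, $X$ contains a rectifiable
Jordan curve. So there is a homeomorphism $h_0:\Sp\to X$ that is Lipschitz on
the equator $\Sigma_0$. Read in bi-Lipschitz charts, the two hemispheres are
cells, which form generation $0$. Every cell will carry a {\em label} $r$
that bounds its size, and these two are labeled by their sizes.

Given generation $j$, apply Proposition \ref{step} to each of its cells, with
its label $r$, with $w=w(r)$, and with some $\eps\le w(r)$. Take $\eps$ so
small that the bricks, carried back to $\Sp$ through all earlier charts, have
diameter at most $1/(j+1)$. The resulting cells form generation $j+1$. A core
gets the label $r_F=C_0w(r)$, and a brick the label
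$r_F=\eps\Lambda_F^{-b}$. By (\ref{scales}) for cores, and because $1/b<p/2$
for bricks,
\begin{equation}\label{child}
r_F\le C_0w(r)\le r/2\,,\qquad \Lambda_F\le(r/r_F)^{p/2+o(1)}\,,
\end{equation}
where $o(1)$ is uniform in $F$ as $r\to0$. We obtain increasing finite graphs
$\Sigma_j\subset\Sp$ and homeomorphisms $h_j:\Sp\to X$. For $k\ge j$, the
maps $h_k$ and $h_j$ agree on $\Sigma_j$ and send each face of $\Sigma_j$
onto the same set.

\medskip
\noindent{\bf The limit is a homeomorphism.} The labels are at least halved
at each generation, so the images in $X$ of the faces of $\Sigma_j$ have
diameters tending uniformly to $0$. The same is true of the faces themselves.
Otherwise, K\"onig's lemma would give a nested sequence of faces with
diameters bounded below. By our choice of $\eps$, it would contain only
finitely many bricks. But a nested sequence of cores, read in the chart of
the first one, is a sequence of discs whose radii are at least halved at each
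step, a contradiction. It follows that both $h_j$ and $h_j^{-1}$ converge
uniformly. The limit $f$ of $h_j$ is therefore a homeomorphism.

\medskip
\noindent{\bf The limit is H\"older.} Fix $\alpha<2/p$ and
$\kappa\in(\alpha p/2,1)$. For a cell $\ph$ of the construction, with label
$r$, read $f$ in the disc on which $\ph$ is defined. Let $H_j(\ph)$ be the
$\alpha$-H\"older constant of its restriction to the graph drawn in this disc
after $j$ further generations. Then $H_0(\ph)\le2r$, and we claim that
\begin{equation}\label{rec}
H_{j+1}(\ph)\le2n^Cr+2\max_F\Lambda_F^\alpha H_j(\ph_F)\,.
\end{equation}
Indeed, cut the segment between two points of the graph at its first and last
points on $\Sigma$, if there are any. The middle piece is controlled by
$[\ph|_\Sigma]_b$. Each of the at most two other pieces lies in a face $F$.
The chart $\chi_F$ is $\Lambda_F$-Lipschitz along it, and sends its ends to
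the graph used in the definition of $H_j(\ph_F)$.

By (\ref{scales}) and (\ref{child}), there is $r_0>0$ such that for
$r\le r_0$,
$$2n^Cr\le\frac{r^\kappa}3\,,\qquad
\Lambda_F^\alpha\,r_F^\kappa\le
r^\kappa\Big(\frac{r_F}{r}\Big)^{\kappa-\alpha p/2-o(1)}\le\frac{r^\kappa}3\,.$$
By induction on $j$, (\ref{rec}) gives $H_j(\ph)\le r^\kappa$ for all $j$ and
all cells with label $r\le r_0$. Only finitely many cells have a larger
label. Finitely many further uses of (\ref{rec}) show that
$\sup_jH_j<\infty$ for the two hemispheres. As $\bigcup_j\Sigma_j$ is dense,
$f$ is $\alpha$-H\"older on each closed hemisphere, hence on $\Sp$. The
construction did not depend on $\alpha$, so the proof is complete. \cq

\section{Proofs of Theorems \ref{T1} and \ref{T2}}\label{sec:random}

Suppose that a geodesic sphere $X$ carries a finite measure $\mu$ such that
for every $\eps>0$ there is $A<\infty$ with
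\begin{equation}\label{vol}
A^{-1}r^{p+\eps}\le\mu(B(x,r))\le Ar^{p-\eps}\,,\qquad x\in X,\ 0<r\le1\,.
\end{equation}
Comparing the volumes of disjoint balls gives (\ref{qa}), so Theorem \ref{T3}
applies if $p>2$. Conversely, if $X$ is an $\alpha$-H\"older image of $\Sp$,
it is covered by $O(r^{-2/\alpha})$ balls of radius $r$, and (\ref{vol})
forces $\alpha\le2/p$.

\medskip
\noindent{\bf Proof of Theorem \ref{T2}.} The space $S_\gamma$ is a geodesic
sphere \cite{DFGPS,GM}. Ang, Falconet \& Sun \cite[Theorem 1.1]{AFS} prove
that for the whole-plane Gaussian free field, (\ref{vol}) holds almost surely
with $p=d_\gamma$, for $x$ in any compact set. Mark three points of
$S_\gamma$, sampled independently from its area measure. By \cite{AHS}, up to
an absolutely continuous change of law, the field of $S_\gamma$ is then a
whole-plane free field plus a random function that is continuous away from
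the marks. Such a function changes lengths and areas by locally bounded
factors. So (\ref{vol}) holds for $x$ in any compact set avoiding the marks.
A second independent triple of marks is almost surely disjoint from the
first, and this gives (\ref{vol}) on all of $S_\gamma$. \cq

\noindent{\bf Proof of Theorem \ref{T1}.} We recall the construction of $S$
\cite{LG07,LG13}, ignoring a multiplicative constant in the metric. Let
$\mathbf e$ be a normalized Brownian excursion and, given $\mathbf e$, let
$Z$ be Brownian motion indexed by the tree that $\mathbf e$ encodes. There is
a surjection $\Pi:[0,1]\to S$, H\"older continuous of every order less than
$1/4$, and $\mu$ is the image of Lebesgue measure under $\Pi$. This gives the
lower bound in (\ref{vol}) with $p=4$. The upper bound is
\cite[Corollary 6.2]{LG10}. The first assertion of the theorem follows.

For the second one, we show that almost surely
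\begin{equation}\label{thin}
\liminf_{r\to0}r^{-4}\mu(B(x,r))=0\qquad\mbox{for $\mu$-almost every $x$.}
\end{equation}
We use the cactus bound \cite{CLGM,LG13}, which implies that
$D(\Pi(t),\Pi(s))\ge Z_t-Z_a$ for every point $a$ of the tree on the path
between $t$ and $s$. Fix $t\in(0,1)$. For small $h$, let $a_h$ be the
ancestor of $t$ at distance $h$ from it, and $R_h=Z_t-Z_{a_h}$. Let
$\sigma_h$ be the length of the maximal interval around $t$ on which
$\mathbf e>\mathbf e_t-h$. For $s$ outside this interval, the path from $t$
to $s$ goes through $a_h$. So when $R_h>0$, the open ball $B(\Pi(t),R_h)$ has
volume at most $\sigma_h$.

Near $t$, the increments of $\mathbf e$ are absolutely continuous with
respect to those of a two-sided Brownian motion. By scaling, $\sigma_h/h^2$
is tight as $h\to0$. Hence there is almost surely a sequence $h_k\to0$,
depending only on $\mathbf e$, along which it is bounded. Given $\mathbf e$,
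the process $h\mapsto R_h$ is a Brownian motion, so
$\limsup_kR_{h_k}/\sqrt{h_k}=+\infty$ by Blumenthal's law. Thus
$\sigma_h/R_h^4\to0$ along a subsequence on which $R_h>0$, and Fubini's
theorem yields (\ref{thin}).

Let $\eta>0$. By (\ref{thin}) and the $5r$-covering lemma, there are balls
$B(x_i,r_i)$ that cover $\mu$-almost all of $S$, with $r_i\le1$ and
$\mu(B(x_i,r_i))\le\eta r_i^4$, and such that the balls $B(x_i,r_i/5)$ are
disjoint. Then $\sum_ir_i^4\ge1/\eta$. Suppose that $f:\Sp\to S$ is onto and
that $[f]_{1/2}\le A$, with $A\ge1$. The preimages of the balls
$B(x_i,r_i/5)$ contain disjoint caps of radii $(r_i/5A)^2$, so
$\sum_ir_i^4\le CA^4$. This is a contradiction for small $\eta$. \cq

It remains to justify the first remark of the Introduction. Let
$f:\Sp\to S$ be an $\alpha$-H\"older homeomorphism that sends the normalized
area measure to $\mu$, and take a nontrivial geodesic in $S$. Its preimage is
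an arc, whose $\rho$-neighborhood has area at least a constant times $\rho$.
The map $f$ sends this neighborhood to within distance $O(\rho^\alpha)$ of
the geodesic. By (\ref{vol}), the image has volume
$O(\rho^{\alpha(3-\eps)})$ for every $\eps>0$. Hence $\alpha\le1/3$.

\end{document}
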